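\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper,inner=3cm,outer=3cm,top=3.3cm,bottom=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Loc}{Locus}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}

\begin{document}

\title[On polarized varieties with large canonical threshold]{On polarized varieties with large canonical threshold and the conjecture of Beltrametti and Sommese}
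\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical threshold $\mu$ of a polarized variety is the rational counterpart of the codegree of a lattice polytope, and it is large for every dual defective manifold. Beltrametti and Sommese conjectured that for an $n$-dimensional polarized manifold it agrees with the nef value as soon as $\mu>(n+1)/2$, so that the manifold is fibered in Fano manifolds. We prove this conjecture in all dimensions, in a form that also applies to families of ample line bundles. At $\mu=(n+1)/2$ we show that the only exceptions are blow-ups of $\Pro^n$ along linear subspaces. For arbitrarily singular varieties we prove that the lines through a general point sweep out a set of dimension at least $2\mu-n-2$.
\end{abstract}

\maketitle

\section{Introduction}

We begin with our conventions. Varieties are irreducible and projective, and they are complex unless another field is named. A \emph{manifold} is a smooth variety, and $n\geq 1$ always denotes the dimension of $X$. We write $\equiv$ for numerical equivalence and $\rho(X)$ for the Picard number. For an ample $\R$-divisor $H$ on a manifold $X$, the \emph{canonical threshold} and the \emph{nef value} are
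\begin{align*}
\mu(H)&\coloneqq\inf\{t\geq0 : K_X+tH\text{ is pseudo-effective}\},\\
\tau(H)&\coloneqq\inf\{t\geq0 : K_X+tH\text{ is nef}\}.
\end{align*}
One always has $\mu(H)\leq\tau(H)$. If $L$ is an ample line bundle on a singular variety, $\mu(L)$ is defined by the same formula for the pull-back of $L$ to a resolution. A \emph{line} is a rational curve $C$ with $L\cdot C=1$. For the polarized toric variety of a lattice polytope $P$, the threshold is known as the \emph{$\Q$-codegree} $\mu(P)$. It is a lower bound for the codegree, the first dilation factor for which $P$ has an interior lattice point \cite{DHNP}.

The study of discriminants has repeatedly linked three properties: dual defectivity, large codegree, and the existence of a Cayley structure. Borger and Nill \cite{BN} showed that the Minkowski sum of a defective spanning family of at most $n+1$ full-dimensional configurations in $\Z^n$ has no interior lattice points. They did so by playing a Cayley structure against a bound on the codegree, and thereby settled a conjecture from \cite{CCDDS}. For a single smooth polytope, being defective, having codegree above $(n+2)/2$, and being a strict Cayley polytope with more than $(n+2)/2$ summands are equivalent \cite{DDP,DN}.

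Outside the toric world, Cayley structures are replaced by fibrations. A manifold embedded by $L$ with dual defect $\delta>0$ satisfies $\mu(L)=\tau(L)=(n+\delta+2)/2$, and $K_X+\mu(L)L$ defines a fibration \cite{Ein,BFS}. Beltrametti and Sommese conjectured that a large threshold alone forces such a fibration: \emph{every polarized manifold with $\mu(L)>(n+1)/2$ satisfies $\mu(L)=\tau(L)$}. We refer to \cite{BS94} and \cite[Conjecture~7.1.8]{BS95}, and to \cite{DN,DHNP} for this formulation and its role as the model for the Cayley conjectures on lattice polytopes. As reported in \cite{DN}, the conjecture was known for $n\leq7$ and in further special cases. The same paper proves it for toric manifolds with $\mu(L)>(n+2)/2$.

Our main result proves the conjecture and also decides the boundary case.

\begin{thm}\label{thm:main}
Let $H$ be an ample $\R$-divisor on a manifold $X$, and let $e>0$ be such that $H\cdot C\geq e$ for all rational curves $C\subset X$.
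\begin{enumerate}[label=(\alph*)]
\item If $e\,\mu(H)>(n+1)/2$, then $\mu(H)=\tau(H)$. If moreover $H$ is a $\Q$-divisor, then $K_X+\mu(H)H$ is semiample and defines a morphism onto a variety of smaller dimension, and every extremal ray contracted by this morphism is of fiber type.
\item If $e\,\mu(H)=(n+1)/2$, then $\mu(H)=\tau(H)$ unless $X$ is the blow-up of $\Pro^n$ along a linear subspace of codimension greater than $(n+3)/2$ and $H\equiv e(2h-E)$. Here $h$ is the pull-back of a hyperplane and $E$ is the exceptional divisor.
\end{enumerate}
\end{thm}

The case $e=1$ is the conjecture.

\begin{cor}\label{cor:BS}
Let $L$ be an ample line bundle on a manifold $X$ with $\mu\coloneqq\mu(L)>(n+1)/2$. Then $\mu=\tau(L)$, and this number is an integer. The divisor $K_X+\mu L$ defines a fibration whose general fiber $F$ is a Fano manifold with $-K_F=\mu L|_F$.
\end{cor}

\begin{proof}
In view of Theorem~\ref{thm:main} only the integrality needs an argument. By the cone theorem there is a rational curve $C$ with $\mu L\cdot C=-K_X\cdot C\leq n+1$. Hence $L\cdot C=1$ and $\mu=-K_X\cdot C$.
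\end{proof}

For the sum of $k+1$ ample line bundles, or the determinant of an ample vector bundle of rank $k+1$, one may take $e=k+1$. So the required threshold decreases as the family grows. In the toric case this gives a common Cayley structure. We denote by $\Delta_s$ the standard unimodular $s$-simplex.

\begin{cor}\label{cor:toric}
Let $P_0,\dots,P_k\subset\R^n$ be smooth $n$-dimensional lattice polytopes with the same normal fan, and let $\mu\coloneqq\mu(P_0+\dots+P_k)$. If $(k+1)\mu>(n+1)/2$, then there are a lattice projection $\pi\colon\Z^n\to\Z^s$ and positive integers $m_i$ such that each $\pi(P_i)$ is a translate of $m_i\Delta_s$ and
\[
\mu\cdot(m_0+\dots+m_k)=s+1 .
\]
In particular, a smooth polytope with $\mu(P)>(n+1)/2$ is a Cayley sum of exactly $\mu(P)$ polytopes.
\end{cor}

\begin{proof}
Let $L_i$ be the ample line bundle given by $P_i$ on the common toric manifold $X$, and let $H\coloneqq L_0+\dots+L_k$. Theorem~\ref{thm:main} provides an extremal contraction of fiber type on whose fibers $K_X+\mu H$ is numerically trivial. Its general fiber is a toric manifold of Picard number one \cite{Reid}, hence some $\Pro^s$. Restricting characters to the torus of this fiber gives $\pi$, and $\pi(P_i)$ is the polytope of $L_i|_{\Pro^s}=\Oc(m_i)$. The displayed equation says that $K_X+\mu H$ has degree zero on $\Pro^s$. For $k=0$ it forces $m_0=1$.
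\end{proof}

The hypothesis holds, for example, if $k+1\geq(n+1)/2$ and $\mu>1$. The condition $\mu>1$ is a rational strengthening of the absence of interior lattice points that appears in \cite{BN}.

In Corollary~\ref{cor:BS} the lines through a general point sweep out a set of dimension $\mu-1$. On singular varieties this fails, but a linear bound survives.

\begin{thm}\label{thm:sing}
Let $L$ be an ample line bundle on an arbitrary variety $X$. Let $\lambda$ be the dimension of the union of all lines through a general point of $X$, with $\lambda=-1$ if there are none. Then
\[
\lambda\geq 2\mu(L)-n-2 .
\]
\end{thm}

\begin{rem}\label{rem:exc}
The exceptions in Theorem~\ref{thm:main}(b) do occur, so the bound in the conjecture is sharp. Let $X$ be the blow-up of $\Pro^n$ along a linear subspace of codimension $c>(n+3)/2$, and let $L\coloneqq2h-E$. Then
\[
K_X+tL=(2t-n-1)h+(c-1-t)E .
\]
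The nef cone is spanned by $h$ and $h-E$, and the pseudo-effective cone by $E$ and $h-E$. Therefore $\mu(L)=(n+1)/2$, while $\tau(L)=c-1$.
\end{rem}

\begin{rem}
Theorem~\ref{thm:sing} is an equality for $(\Pro^n,\Oc(1))$ and $(\Pro^n,\Oc(2))$. For $a\geq2$ and $l\geq1$, the cone with vertex $\Pro^{l-1}$ over the second Veronese embedding of $\Pro^{a-1}$ has $n=a+l-1$, $\mu=l+a/2$ and $\lambda=l=2\mu-n-1$. So the theorem is nearly sharp throughout its range, and without smoothness a large threshold need not be an integer.

A lattice polytope is a Cayley sum of $r+1$ polytopes exactly if its toric variety is covered by $r$-planes \cite{Ito}. In the form $n-\lambda\leq2(n+1-\mu)$, Theorem~\ref{thm:sing} is thus the counterpart for arbitrary varieties of the bound proposed for polytopes in \cite[Conjecture~3]{DHNP}. All our results concern the rational threshold. We make no claim about the integral codegree.
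\end{rem}

\begin{rem}
The essential input is the optimal bend-and-break theorem of Jovanovic, Lehmann and Riedl \cite{JLR}, which replaces the constant $2n$ of Miyaoka and Mori \cite{MM} by $n+1$. Applied to $L$, it shows that $X$ is covered by lines if $\mu(L)>(n+1)/2$, but it does not control their anticanonical degree. We apply it instead to the nef divisor $K_X+\tau(H)H$. The resulting bound exactly matches the one obtained by intersecting loci of rational curves, a method going back to \cite{Wis,BSW}. Our treatment of the boundary case is in the spirit of \cite{AO05}. Theorem~\ref{thm:sing} comes from breaking a curve twice at the same point.
\end{rem}

\subsection*{Organization of the paper} Section~2 collects facts on rational curves and proves the breaking statements we need. Theorems~\ref{thm:main} and~\ref{thm:sing} are proved in Section~3.

\section{Basics of Rational Curves}

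We first recall standard material, for which \cite{Kol} is a general reference.

\begin{defn}
A \emph{family} of rational curves on a manifold $X$ is an irreducible component $V$ of the normalized space of rational curves. It is \emph{covering} if its members pass through a general point, and \emph{unsplit} if it is proper. We write $V_y$ for the members through a point $y$ and $\Loc(V_y)$ for their union. For a subvariety $F$, the union of the members meeting $F$ is $\Loc(V)_F$.
\end{defn}

Only finitely many families have degree below a given bound with respect to an ample $\R$-divisor. Every rational curve through a very general point belongs to a covering family. Properness of $V$ or $V_y$ can fail only if members degenerate to a reducible or non-reduced cycle of rational curves. In particular, in the setting of Theorem~\ref{thm:main} a family with $H\cdot V<2e$ is unsplit. An unsplit covering family has a member through every point.

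\begin{prop}\label{prop:loci}
Let $V$ be a covering family on a manifold $X$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $V$ is unsplit and $y$ is arbitrary, or that $y$ is very general and $V_y$ is proper. Then each component of $\Loc(V_y)$ contains $y$ and has dimension at least $-K_X\cdot V-1$, and all its curves are numerically proportional to $V$.
\item Suppose that $V$ is unsplit and that the curves in a subvariety $F$ all lie on one ray not containing the class of $V$. Then $\dim\Loc(V)_F\geq\dim F-K_X\cdot V-1$, and every curve in $\Loc(V)_F$ is numerically a linear combination of $V$ and a curve in $F$.
\end{enumerate}
\end{prop}

For (a) see \cite[IV.2.6, II.4.21]{Kol}, and for (b) see \cite[Lemmas~5.1 and~5.4]{ACO}. The \emph{length} of a $K_X$-negative extremal ray is the least anticanonical degree of a rational curve in it.

\begin{prop}\label{prop:rays}
Let $\varphi\colon X\to X'$ be the contraction of an extremal ray of length $\ell$ on a manifold $X$.
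\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite[Theorem~1.1]{Wis})} If $F$ is a component of a non-trivial fiber and $E\supseteq F$ is a component of the exceptional locus, then $\dim E+\dim F\geq n+\ell-1$.
\item \textup{(\cite[Theorem~5.1]{AO02})} If $\varphi$ is divisorial and all non-trivial fibers have dimension $\ell$, then $X'$ is smooth and $\varphi$ is the blow-up of a submanifold of codimension $\ell+1$.
\end{enumerate}
\end{prop}

Part (a) of the next proposition is the key step of \cite{JLR}. We give a proof by intersecting ample divisors, which also yields the refinement (b).

\begin{prop}\label{prop:break}
Let $X\subseteq\Pro^N$ be a variety over an algebraically closed field of any characteristic. Let $C$ be a smooth projective curve of genus $g$ with distinct points $p_1,\dots,p_k$, and let $x_1,\dots,x_k\in X$. Let $M\subseteq\Mor(C,X)$ be an irreducible constructible set of morphisms $f$ of degree $d>2g$ with $f(p_i)=x_i$ for all $i$.
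\begin{enumerate}[label=(\alph*)]
\item If $\dim M\geq k$, then $f_*[C]\equiv R_1+\dots+R_k+Z$, where $R_i$ is a rational curve through $x_i$ and $Z$ is effective.
\item Let $\Oc_X(1)=L^{\otimes a}$, and suppose that for each $i$ the union $\Lambda_i$ of the lines through $x_i$ has dimension at most $\lambda\geq-1$. If $\dim M\geq k(\lambda+2)$, then $L\cdot f_*[C]\geq2k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal P$ be a Poincar\'e bundle on $C\times\Pic^d(C)$ and $\mathcal E$ its direct image on $\Pic^d(C)$. Let $Q$ be the projective bundle of one-dimensional subspaces of $\mathcal E^{\oplus(N+1)}$. A point $\xi\in Q$ is a line bundle of degree $d$ together with a non-zero tuple $s=(s_0,\dots,s_N)$ of sections, up to scaling. We write $\ord_p\xi$ for the least vanishing order of the $s_j$ at $p$. The set $M$ injects into $Q$, and we let $\overline M$ be its closure.

The universal tuple consists of sections of $\mathcal P\otimes\Oc_Q(1)$ on $C\times Q$. We claim that the restriction $\Theta_p$ of this bundle to $\{p\}\times Q$ is ample. It does not depend on the choice of $\mathcal P$, so we may take $\mathcal P$ trivial along $p$, and then $\Theta_p=\Oc_Q(1)$. The projective bundle of one-dimensional subspaces of $\mathcal E$ is the symmetric power $C^{(d)}$, and its bundle $\Oc(1)$ is given by the divisor $p+C^{(d-1)}$. This divisor is ample, since its pull-back to $C^d$ is. So $\mathcal E^\vee$ is ample, hence so is $(\mathcal E^\vee)^{\oplus(N+1)}$, which is the claim.

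Next we describe the limit belonging to a point $\xi\in\overline M$. Choose a smooth pointed curve $(T,0)$ mapping to $\overline M$, with $0\mapsto\xi$ and all other points mapping into $M$. The tuple on $C\times T$ has finitely many common zeros, all on $C\times\{0\}$. After blowing up points we obtain a surface $S$ and a morphism $G\colon S\to X$. Write the central fiber as $C_0+\sum_p\Phi_p$ and the fixed part of the tuple as $\sum_pW_p$, where $C_0\cong C$, and $\Phi_p$ and $W_p$ are supported over $(p,0)$. With $f_0\coloneqq G|_{C_0}$ and $Z_p\coloneqq G_*\Phi_p$ we get
\begin{equation}\label{eq:limit}
f_*[C]\equiv (f_0)_*[C]+\sum_pZ_p,\qquad
\deg Z_p=-W_p\cdot\Phi_p=W_p\cdot C_0=\ord_p\xi .
\end{equation}
If $\ord_p\xi>0$, the support of $Z_p$ is a connected union of rational curves containing $f_0(p)$. For $p=p_i$ it also contains $x_i$, because $G$ maps the strict transform of $\{p_i\}\times T$ to $x_i$.

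(a) Choose a linear form $u_i$ that does not vanish at $x_i$. Then $u_i(s(p_i))$ is a section of $\Theta_{p_i}$. On $\overline M$ the vector $s(p_i)$ is either zero or represents $x_i$, so this section vanishes exactly where $\ord_{p_i}\xi>0$. By ampleness, the common zero locus $M_1\subseteq\overline M$ of these $k$ sections is non-empty and has dimension at least $\dim M-k$. Now apply \eqref{eq:limit} to any $\xi\in M_1$.

(b) Give $M_1$ its reduced structure. By \eqref{eq:limit} we have $\ord_{p_i}\xi=a\,(L\cdot Z_{p_i})\geq a$ for all $\xi\in M_1$. So, after fixing a local parameter at $p_i$, the Taylor coefficient $v_i$ of order $a$ of $s$ at $p_i$ is a section of $\Theta_{p_i}^{\oplus(N+1)}$ on $M_1$. Choose $\lambda+1$ linear forms without a common zero on $\Lambda_i$ and evaluate them at $v_i$. For all $i$ together this gives $k(\lambda+1)\leq\dim M_1$ sections of ample line bundles. They have a common zero $\xi\in M_1$.

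Suppose that $L\cdot Z_{p_i}=1$ for this $\xi$. Then $Z_{p_i}$ is a line containing both $x_i$ and $f_0(p_i)$. Moreover $\ord_{p_i}\xi=a$, so $v_i$ is non-zero and represents $f_0(p_i)\in\Lambda_i$. This contradicts the choice of the linear forms. Hence $L\cdot Z_{p_i}\geq2$ for all $i$, and the claim follows from \eqref{eq:limit}.
\end{proof}

\begin{rem}\label{rem:frob}
Large sets $M$ come from Mori's use of the Frobenius morphism. Let $f\colon C\to X$ be a non-constant morphism from a smooth curve of genus $g$ to a smooth variety in characteristic $p$, and put $\kappa\coloneqq-K_X\cdot f_*[C]$. Composing with a Frobenius morphism of degree $q=p^m$ multiplies the class $f_*[C]$ by $q$ and keeps the genus. By \cite[II.1.7]{Kol}, the deformations of the composition that fix the images of $k$ given points have dimension at least
\begin{equation}\label{eq:dim}
q\kappa+n(1-g)-nk .
\end{equation}
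\end{rem}

We need the theorem of \cite{JLR} only in the following form.

\begin{cor}[Jovanovic, Lehmann, Riedl]\label{cor:JLR}
Let $D$ be an ample $\R$-divisor on a manifold $X$, let $C\subset X$ be a curve with $K_X\cdot C<0$, and let $B\subset X$ be a closed subset not containing $C$. For every
\[
b>(n+1)\frac{D\cdot C}{-K_X\cdot C}
\]
there is a rational curve $R\not\subseteq B$ with $D\cdot R\leq b$.
\end{cor}

\begin{proof}
Assume that there is none, and spread out all data over a finitely generated subring of the complex numbers. The non-constant morphisms $\Pro^1\to X$ of $D$-degree at most $b$ with image not in $B$ form a scheme of finite type over this ring, with empty generic fiber. So the assumption persists for some reduction to positive characteristic.

There we apply Remark~\ref{rem:frob} to the normalization of $C$, with $k\coloneqq\lfloor(q\kappa+n(1-g))/(n+1)\rfloor$ points whose images lie outside $B$. The number \eqref{eq:dim} is at least $k$. For large $q$, Proposition~\ref{prop:break}(a) therefore gives $q\,D\cdot C>kb$. Letting $q\to\infty$ yields $D\cdot C\geq\kappa b/(n+1)$, contrary to the choice of $b$.
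\end{proof}

\section{Proofs of the Main Theorems}

Two further results from the literature will be used.

\begin{thm}[Boucksom, Demailly, P\u{a}un, Peternell \cite{BDPP}]\label{thm:BDPP}
An $\R$-divisor on a manifold that is not pseudo-effective has negative degree on the members of some family of curves covering the manifold.
\end{thm}

\begin{thm}[Cho, Miyaoka, Shepherd-Barron \cite{CMSB}]\label{thm:CMSB}
If $X$ is a uniruled manifold and $-K_X\cdot C\geq n+1$ for all rational curves $C$ through a very general point, then $X\cong\Pro^n$.
\end{thm}

The proof of Theorem~\ref{thm:main} compares two estimates for a covering family. The first one uses the threshold.

\begin{lem}\label{lem:family}
Let $H$ be an ample $\R$-divisor on a manifold $X$ with $\mu(H)=1$, let $\tau\coloneqq\tau(H)$, and let $x\in X$ be very general. Then there is a covering family $V$ such that $V_x$ is non-empty and proper and
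\[
(K_X+\tau H)\cdot V\leq(n+1)(\tau-1).
\]
\end{lem}

\begin{proof}
Fix $\tau'>\tau$ and $b>(n+1)(\tau'-1)$. The divisor $D\coloneqq K_X+\tau'H$ is ample. For $0<\varepsilon<1$, Theorem~\ref{thm:BDPP} gives curves $C$ covering $X$ with $-K_X\cdot C>(1-\varepsilon)H\cdot C$. They satisfy
\[
\frac{D\cdot C}{-K_X\cdot C}<\frac{\tau'}{1-\varepsilon}-1 .
\]
Taking $\varepsilon$ small, we see from Corollary~\ref{cor:JLR} that no proper closed subset contains all rational curves of $D$-degree at most $b$. These curves form finitely many families, so one of the families is covering, and some rational curve of $D$-degree at most $b$ passes through $x$.

Take a rational curve of least $D$-degree through $x$, and let $V$ be its family. Then $V$ is covering and $D\cdot V\leq b$. Moreover $V_x$ is proper, since a degeneration would have a component of smaller degree through $x$. Proposition~\ref{prop:loci}(a) gives $-K_X\cdot V\leq n+1$, and hence $\tau'H\cdot V\leq b+n+1$.

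Now let $\tau'\to\tau$ and $b\to(n+1)(\tau-1)$ along a sequence. The $H$-degrees of the resulting families are bounded, so one family occurs infinitely often. It has the required properties.
\end{proof}

The second estimate uses a birational ray.

\begin{lem}\label{lem:meet}
Let $\varphi\colon X\to X'$ be a birational contraction of an extremal ray of length $\ell$ on a manifold $X$, and let $V$ be an unsplit covering family. Then
\[
-K_X\cdot V+\ell\leq n+1 .
\]
If equality holds, then $X'$ is a manifold with $\rho(X')=1$, and $\varphi$ is the blow-up of a submanifold of codimension $\ell+1$.
\end{lem}

\begin{proof}
As $\varphi$ is birational and $V$ is covering, the class of $V$ is not on the ray. Let $F$ be a component of a non-trivial fiber, let $y\in F$, and let $G$ be a component of $\Loc(V_y)$. By Proposition~\ref{prop:loci}(a), the intersection $F\cap G$ contains $y$ but no curve. Since $X$ is smooth, $\dim F+\dim G\leq n$. Together with Propositions~\ref{prop:loci}(a) and~\ref{prop:rays}(a) we obtain
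\[
\ell\leq\ell+\codim E-1\leq\dim F\leq n+1+K_X\cdot V,
\]
where $E\supseteq F$ is a component of the exceptional locus. This proves the inequality.

In the case of equality, $E$ is a divisor and $\dim F=\ell$ for every $F$, so Proposition~\ref{prop:rays}(b) applies. Furthermore, Proposition~\ref{prop:loci}(b) shows first that $\Loc(V)_F=X$, and then that $\rho(X)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplying $H$ and $e$ by $\mu(H)$, we may assume that $\mu(H)=1$ and $2e\geq n+1$. Suppose that $\tau\coloneqq\tau(H)>1$. We show that $2e=n+1$ and that $(X,H)$ is one of the exceptions in (b).

By the cone theorem there is an extremal ray on which $K_X+\tau H$ vanishes. On this ray the pseudo-effective divisor $K_X+H$ is negative, so its contraction $\varphi\colon X\to X'$ is birational. Let $\Gamma$ be a rational curve that computes its length $\ell$. Then
\begin{equation}\label{eq:length}
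\ell=\tau H\cdot\Gamma\geq\tau e .
\end{equation}

Let $x$ and $V$ be as in Lemma~\ref{lem:family}. If $-K_X\cdot V\geq n+1$, then Proposition~\ref{prop:loci}(a) gives $\Loc(V_x)=X$ and $\rho(X)=1$, which is incompatible with the existence of $\varphi$. Hence $-K_X\cdot V\leq n$, and
\[
\tau H\cdot V\leq(n+1)(\tau-1)+n<(n+1)\tau\leq2e\tau .
\]
So $H\cdot V<2e$, and $V$ is unsplit. We may therefore combine Lemma~\ref{lem:family}, Lemma~\ref{lem:meet} and \eqref{eq:length}:
\begin{align*}
(n+1)(\tau-1)&\geq\tau H\cdot V+K_X\cdot V\\
&\geq\tau e+\ell-(n+1)\\
&\geq2\tau e-(n+1)\\
&\geq(n+1)(\tau-1).
\end{align*}
All these inequalities are equalities. In particular $2e=n+1$, which proves the first assertion of (a).

We continue with (b). The equalities also give $H\cdot\Gamma=e$ and $-K_X\cdot V+\ell=n+1$. By Lemma~\ref{lem:meet}, $X'$ is a manifold with $\rho(X')=1$, and $\varphi$ is the blow-up of a submanifold $Y$ of codimension $\ell+1$. Let $E$ be the exceptional divisor and let $H'\coloneqq\varphi_*H$, which is ample. The curve $\Gamma$ is a line in a fiber of $E\to Y$, so $E\cdot\Gamma=-1$ and $H\equiv\varphi^*H'-eE$. Using $\ell=\tau e$ we get
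\[
K_X+tH\equiv\varphi^*(K_{X'}+tH')+(\tau-t)eE .
\]
For $t\leq\tau$, the left-hand side is thus pseudo-effective if and only if $K_{X'}+tH'$ is. Hence $\mu(H')=1$. As $\rho(X')=1$, this means $-K_{X'}\equiv H'$, and in particular $X'$ is uniruled.

Let $C'$ be a rational curve through $\varphi(x)$, and let $C$ be its strict transform. Then
\[
-K_{X'}\cdot C'=H\cdot C+e\,(E\cdot C),
\]
where $H\cdot C\geq e$ and $E\cdot C$ is a non-negative integer. Assume that this number is smaller than $n+1=2e$. Then $E\cdot C=0$ and $H\cdot C<2e$. So $C$ belongs to an unsplit covering family with $-K_X\cdot C=H\cdot C\geq e$. Since $\ell>e$, this contradicts Lemma~\ref{lem:meet}. By Theorem~\ref{thm:CMSB} we conclude that $X'\cong\Pro^n$, and therefore $H\equiv(n+1)h-eE=e(2h-E)$.

If a line of $\Pro^n$ joining two points of $Y$ were not contained in $Y$, the ample class $2h-E$ would have non-positive degree on its strict transform. So $Y$ is a linear subspace. Its codimension is $\ell+1>e+1=(n+3)/2$. This proves (b).

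It remains to prove the second assertion of (a). If $H$ is a $\Q$-divisor, then $\mu(H)=\tau(H)$ is rational by the rationality theorem. So after our normalization $H$ is still a $\Q$-divisor, and $2e>n+1$. The nef divisor $K_X+H$ is semiample by the base point free theorem. It is not big, so it defines a morphism whose general fiber is a Fano manifold of positive dimension. Such a fiber is covered by rational curves of anticanonical degree at most $n+1$ \cite[V.1.6]{Kol}. We thus obtain a covering family $V$ on $X$ with
\[
e\leq H\cdot V=-K_X\cdot V\leq n+1<2e,
\]
and this family is unsplit. Every extremal ray on which $K_X+H$ vanishes has length at least $e$. If such a ray were birational, Lemma~\ref{lem:meet} would give $2e\leq n+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
We may assume that $\mu(L)>0$. Let $\pi\colon\widetilde X\to X$ be a resolution and let $0<t<\mu(L)$. The set of pairs of points of $X$ lying on a common line is constructible. Hence there is a dense open set $U\subseteq X$ over which $\pi$ is an isomorphism, and such that the lines through any point of $U$ sweep out a set of dimension at most $\lambda$. By Theorem~\ref{thm:BDPP} there is a non-constant morphism $f\colon C\to\widetilde X$ from a smooth curve of some genus $g$, with image meeting $\pi^{-1}(U)$, such that
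\[
\kappa\coloneqq-K_{\widetilde X}\cdot f_*[C]>t\,d,\qquad\text{where } d\coloneqq\pi^*L\cdot f_*[C]>0 .
\]
Embed $X$ by a power of $L$ and spread out all data. The two properties of $U$ are constructible, so they persist for some reduction to positive characteristic.

There we apply Remark~\ref{rem:frob} to $f$, with
\[
k\coloneqq\left\lfloor\frac{q\kappa+n(1-g)}{n+\lambda+2}\right\rfloor
\]
points whose images lie in $\pi^{-1}(U)$. The number \eqref{eq:dim} is then at least $k(\lambda+2)$. The image of each of the deformations meets $\pi^{-1}(U)$, so they remain distinct after composition with $\pi$. For large $q$, Proposition~\ref{prop:break}(b) gives $qd\geq2k$. Letting $q\to\infty$, we obtain
\[
t<\frac{\kappa}{d}\leq\frac{n+\lambda+2}{2}.
\]
As $t<\mu(L)$ was arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{CCDDS13}

\bibitem[ACO04]{ACO} M.~Andreatta, E.~Chierici and G.~Occhetta, \emph{Generalized Mukai conjecture for special Fano varieties}, Cent. Eur. J. Math. \textbf{2} (2004), 272--293.

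\bibitem[AO02]{AO02} M.~Andreatta and G.~Occhetta, \emph{Special rays in the Mori cone of a projective variety}, Nagoya Math. J. \textbf{168} (2002), 127--137.

\bibitem[AO05]{AO05} M.~Andreatta and G.~Occhetta, \emph{Fano manifolds with long extremal rays}, Asian J. Math. \textbf{9} (2005).

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[BFS92]{BFS} M.~C. Beltrametti, M.~L. Fania and A.~J. Sommese, \emph{On the discriminant variety of a projective manifold}, Forum Math. \textbf{4} (1992), 529--547.

\bibitem[BN18]{BN} C.~Borger and B.~Nill, \emph{On defectivity of families of full-dimensional point configurations}, arXiv:1801.07467.

\bibitem[BS94]{BS94} M.~C. Beltrametti and A.~J. Sommese, \emph{Some effects of the spectral values on reductions}, Classification of algebraic varieties (L'Aquila, 1992), Contemp. Math. \textbf{162}, Amer. Math. Soc., 1994.

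\bibitem[BS95]{BS95} M.~C. Beltrametti and A.~J. Sommese, \emph{The adjunction theory of complex projective varieties}, de Gruyter, Berlin, 1995.

\bibitem[BSW92]{BSW} M.~C. Beltrametti, A.~J. Sommese and J.~A. Wi\'sniewski, \emph{Results on varieties with many lines and their applications to adjunction theory}, Complex algebraic varieties (Bayreuth, 1990), Lecture Notes in Math. \textbf{1507}, Springer, 1992.

\bibitem[CCDDS13]{CCDDS} E.~Cattani, M.~A. Cueto, A.~Dickenstein, S.~Di~Rocco and B.~Sturmfels, \emph{Mixed discriminants}, Math. Z. \textbf{274} (2013), 761--778.

\bibitem[CMSB02]{CMSB} K.~Cho, Y.~Miyaoka and N.~I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Higher dimensional birational geometry (Kyoto, 1997), Adv. Stud. Pure Math. \textbf{35}, 2002, 1--88.

\bibitem[DDP09]{DDP} A.~Dickenstein, S.~Di~Rocco and R.~Piene, \emph{Classifying smooth lattice polytopes via toric fibrations}, Adv. Math. \textbf{222} (2009), 240--254.

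\bibitem[DHNP13]{DHNP} S.~Di~Rocco, C.~Haase, B.~Nill and A.~Paffenholz, \emph{Polyhedral adjunction theory}, Algebra Number Theory \textbf{7} (2013), 2417--2446. Numbering as in arXiv:1105.2415.

\bibitem[DN10]{DN} A.~Dickenstein and B.~Nill, \emph{A simple combinatorial criterion for projective toric manifolds with dual defect}, Math. Res. Lett. \textbf{17} (2010), 435--448.

\bibitem[Ein86]{Ein} L.~Ein, \emph{Varieties with small dual varieties, I}, Invent. Math. \textbf{86} (1986), 63--74.

\bibitem[Ito15]{Ito} A.~Ito, \emph{Algebro-geometric characterization of Cayley polytopes}, Adv. Math. \textbf{270} (2015), 598--608.

\bibitem[JLR25]{JLR} E.~Jovanovic, B.~Lehmann and E.~Riedl, \emph{Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

\bibitem[MM86]{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. (2) \textbf{124} (1986), 65--69.

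\bibitem[Rei83]{Reid} M.~Reid, \emph{Decomposition of toric morphisms}, Arithmetic and geometry, Vol.~II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 395--418.

\bibitem[Wi\'s91]{Wis} J.~A. Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. \textbf{417} (1991), 141--157.

\end{thebibliography}

\end{document}
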